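\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fin}{F_{\rm in}}
\newcommand{\Fc}{F^{\rm c}}
\newcommand{\Ec}{E^{\rm c}}
\newcommand{\rion}{\rho_{\rm ion}}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Landau damping and the onset of quasineutrality\\ in the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

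\begin{document}
\maketitle

\begin{abstract}
We justify the quasineutral limit of the electron Vlasov--Poisson system, in any dimension, for plasmas that are not quasineutral initially. The data are analytic profiles $\Fin(x,x/\eps,v)$ which oscillate at the Debye length $\eps$, with an amplitude independent of $\eps$, around an inhomogeneous Penrose stable state of arbitrary size. If the charge fluctuation is below a fixed threshold, we prove that the net charge density is $O(e^{-\lambda t/\eps}+\eps^2)$ on a time interval independent of $\eps$. Thus nonlinear Landau damping takes place at each point during a layer of duration $\eps$, and no echo undoes it during the macroscopic evolution. The limit solves the kinetic incompressible Euler equation. Its initial datum is the final state of the damping, in which the electric energy has become heat, and differs from the weak limit of the data. If the wavelength is a small enough fixed fraction of the Debye length, neither smallness nor stability is needed. The proof rests on norms in which the density is a holomorphic function of the field, with no loss of regularity and uniformly in time.
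\end{abstract}

\section{Introduction}

A plasma is expected to be almost neutral, and the usual explanation is dynamical: an excess of charge creates a field, and the electrons move so as to remove it. Rigorous derivations of quasineutral models, however, start from data in which this has already happened. In this paper we describe how a collisionless plasma \emph{becomes} quasineutral, and what it retains from the process.

We consider electrons on the torus $\T^d$, $d\ge1$, in a fixed neutralizing background:
\begin{equation}\label{VP}
(\mathrm{VP}^\eps)\qquad
\left\{
\begin{aligned}
&\partial_tf^\eps+v\cdot\nabla_xf^\eps+E^\eps\cdot\nabla_vf^\eps=0,\qquad E^\eps=-\nabla_x\phi^\eps,\\
&\eps^2\nabla_x\cdot E^\eps=\rho^\eps-\int_{\T^d}\rho^\eps\,dx,\qquad \rho^\eps=\int_{\R^d}f^\eps\,dv.
\end{aligned}
\right.
\end{equation}
The ion density $\rion>0$ and the temperature are of order one, so the Debye length is of order $\eps$. The formal limit as $\eps\to0$ is the kinetic incompressible Euler equation
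\begin{equation}\label{KE}
(\mathrm{KE})\qquad
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla_x\phi,\qquad\int_{\R^d}f\,dv=\rion .
\end{equation}
A bound on the electric energy $\eps^2\|E^\eps\|_{L^2}^2$ does not force $\rho^\eps$ to be close to $\rion$: it allows fluctuations of order one at the Debye length. We therefore take
\begin{equation}\label{data}
f^\eps(0,x,v)=\Fin\Big(x,\frac x\eps,v\Big),\qquad \eps=\frac1N,\quad N=1,2,\dots,
\end{equation}
where $\Fin(x,\theta,v)$ is periodic in $x$ and $\theta$. In the variables $\tau=t/\eps$ and $\theta=x/\eps$ one formally finds, at each point $x$, the \emph{cell problem}
\begin{equation}\label{cell}
\partial_\tau\Fc+v\cdot\nabla_\theta\Fc+\Ec\cdot\nabla_v\Fc=0,\qquad
\Ec=\nabla_\theta\Delta_\theta^{-1}\Big(\int\Fc dv-\rion\Big),\qquad \Fc|_{\tau=0}=\Fin .
\end{equation}
We prove that the solution of \eqref{VP}, \eqref{data} first follows \eqref{cell}, which is Landau damped, and then follows \eqref{KE}, starting from the final state of \eqref{cell}.

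\subsection{Previous results}

\subsubsection*{Quasineutral limits}
For general data of bounded energy, Brenier and Grenier \cite{BG,G95} described the limit up to defect measures, which are left undetermined. Grenier \cite{G96} proved convergence for data that are uniformly analytic in $x$, after removing the macroscopic plasma oscillations. Gagnebin, Iacobelli, Rege and Rossi \cite{GIRR}, whose paper is our starting point, extended his theorem to the relativistic Vlasov--Maxwell system. Asymptotically monokinetic data were treated in \cite{Br,Ma}, and rough perturbations of analytic data, at least exponentially small in a Wasserstein distance, in \cite{HI,Ia}.

In finite regularity the limit can fail near unstable profiles \cite{HH}. It holds near certain stable homogeneous profiles \cite{HH}, for ions with Penrose stable data \cite{HR}, and, by recent work of Bian and Grenier \cite{BiG}, for electrons in dimension one with a class of one-bump data. We refer to \cite{Ia26} for a survey. In all these convergence theorems $\eps E^\eps(0)$ is relatively compact in $L^2$, so that no electric energy is stored at the Debye scale.

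\subsubsection*{Landau damping}
Mouhot and Villani \cite{MV} proved nonlinear Landau damping on the torus for small analytic perturbations of a homogeneous Penrose stable equilibrium. Other proofs, valid in larger Gevrey classes, are given in \cite{BMM,GNR,IPWW}, and damped solutions with a prescribed final state had been constructed in \cite{CM}. Large boxes are studied in \cite{HL}, for a screened interaction and again near a homogeneous equilibrium.

It is well known that a change of scale turns the quasineutral limit into a long-time problem; see for instance \cite{GI,GIRR,BiG}. In this way \cite{MV} applies to \eqref{data} when $\Fin$ does not depend on $x$, in which case the limit is a constant state. Otherwise the rescaled problem is posed in a box of size $1/\eps$, for a time $1/\eps$, around a background that is far from any equilibrium, and whose field displaces the particles by about $t^2/\eps$ wavelengths. To our knowledge, neither the damping nor the limit was known in this situation.

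\subsection{Notation}
We set $\T=\R/2\pi\Z$, give every torus total measure one, and write $\jb a=1+|a|$. A bar denotes the average in $\theta$, and $\Q=\nabla_x\Delta_x^{-1}\nabla_x\cdot$ is the projection on gradients. For $\zeta=(\xi,k,\eta)\in\Z^d\times\Z^d\times\R^d$ we put
\[
|\zeta|=|\xi|+|k|+|\eta|,\qquad e_\zeta(x,\theta,v)=e^{i(\xi\cdot x+k\cdot\theta+\eta\cdot v)},\qquad \widehat F(\zeta)=\int Fe_{-\zeta}\,dx\,d\theta\,dv .
\]
The Fourier coefficients of a function $a(x,\theta)$ are denoted by $\hat a_j$, with $j=(\xi,k)$. The set of complex $(x,\theta,v)$ with $|\mathrm{Im}\,x|,|\mathrm{Im}\,\theta|,|\mathrm{Im}\,v|<\lambda$ is $\Omega(\lambda)$.

A solution of \eqref{VP} or \eqref{cell} is \emph{classical} if it is $C^1$ and if, together with its phase space gradient, it is $O(\jb v^{-d-4})$ on compact time intervals. Classical solutions are unique: since $\nabla\Delta^{-1}$ is bounded on $L^1(\T^d)$, Gronwall's lemma applies to the $L^1$ distance between two of them.

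\subsection{Main results}
Let $\mu(x,v)=\overline{\Fin}$ be the weak limit of the data, and $\tilde\mu(x,\eta)=\int\mu\, e^{-i\eta\cdot v}dv$. We make four assumptions.
\begin{itemize}
\item[(H1)] \emph{Analyticity.} $\Fin\ge0$ extends holomorphically to $\Omega(\lambda_0)$, where $|\Fin|\le M\jb v^{-d-4}$.
\item[(H2)] \emph{Compatibility of the mean with \eqref{KE}.} $\int\mu\,dv=\rion$ and $\nabla_x\cdot\int v\mu\,dv=0$.
\item[(H3)] \emph{Penrose condition.} For $x\in\T^d$, $k\in\Z^d\setminus\{0\}$ and $\mathrm{Re}\,\gamma\ge0$,
\[
\Big|1+\int_0^\infty e^{-\gamma s}s\,\tilde\mu(x,sk)\,ds\Big|\ge c_0 .
\]
\item[(H4)] \emph{Size of the charge under free transport.} For $\tau\ge0$ and $x,\theta\in\T^d$,
\[
\Big|\int\Fin(x,\theta-\tau v,v)\,dv-\rion\Big|\le\delta_0 .
\]
\end{itemize}

\begin{theorem}[Landau damping on a time interval independent of $\eps$]\label{thm1}
Given $d\ge1$, $\lambda_0\in(0,1]$ and $M,c_0>0$, there are $\delta_0,\lambda>0$, and for each $\rion>0$ there are $T,C>0$, with the following property. If $\Fin$ satisfies {\rm(H1)--(H4)}, then for every $\eps=1/N$ the problem \eqref{VP}, \eqref{data} has a unique classical solution on $[0,T]$, and
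\begin{equation}\label{main}
\|\rho^\eps(t)-\rion\|_{L^\infty}\le C\big(e^{-\lambda t/\eps}+\eps^2\big),\qquad
\|E^\eps(t)\|_{L^\infty}\le C\big(\eps^{-1}e^{-\lambda t/\eps}+1\big).
\end{equation}
\end{theorem}

The second theorem identifies the limit, together with the corrector that describes the initial layer.

\begin{theorem}[Quasineutral limit and initial layer]\label{thm2}
Under the same assumptions, and after decreasing $T$ if necessary, the following hold.
\begin{enumerate}
\item[\rm(i)] For every $x$, the cell problem has a global classical solution, and $|\Ec|\le Ce^{-\lambda\tau}$. As $\tau\to\infty$, $\Fc(\tau,x,\theta,\cdot)$ converges weakly to $\mu_\infty(x,\cdot)$, where $\mu_\infty$ is analytic, has the same density and current as $\mu$, and satisfies
\begin{equation}\label{heat}
\int|v|^2\mu_\infty(x,v)\,dv=\int|v|^2\mu(x,v)\,dv+\int_{\T^d}|\Ec(0,x,\theta)|^2d\theta .
\end{equation}
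\item[\rm(ii)] There is a solution $f$ of \eqref{KE} on $[0,T]$, analytic in $(x,v)$, with $f(0)=\mu_\infty$, such that for every $\varphi\in L^1(\jb v^{-d-4}dv)$
\begin{equation}\label{conv}
\int\varphi(v)\Big[f^\eps(t,x,v)-f(t,x,v)-\Fc\Big(\frac t\eps,x,\frac x\eps,v\Big)+\mu_\infty(x,v)\Big]dv\longrightarrow0
\end{equation}
and $\eps E^\eps(t,x)-\Ec(t/\eps,x,x/\eps)\to0$ as $\eps\to0$, uniformly on $[0,T]\times\T^d$.
\end{enumerate}
\end{theorem}

Below the Debye length, the conditions (H3) and (H4) become unnecessary.

\begin{corollary}[Arbitrary amplitude]\label{cor}
Let $\Fin$ satisfy only {\rm(H1)} and {\rm(H2)}, and fix $\kappa>0$ small enough. For $\eps=1/(\kappa N)$, consider \eqref{VP} with datum $\Fin(x,x/(\kappa\eps),v)$. Then Theorems \ref{thm1} and \ref{thm2} apply to $\kappa^2f^\eps$, which solves $(\mathrm{VP}^{\kappa\eps})$. In particular \eqref{main} holds on a time interval independent of $\eps$, and $f^\eps$ converges weakly to a solution of \eqref{KE}.
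\end{corollary}

\begin{remark}
Let $\mu$ be any analytic local Maxwellian of density one with divergence-free mean velocity; such profiles are Penrose stable \cite{MV}. The theorems apply to $\Fin=(1+a(x)\cos\theta_1)\mu$ for small analytic $a$, and the last term of \eqref{heat} is then $a(x)^2/2$. More generally, $\mu_\infty\ne\mu$ whenever the initial density oscillates. The limit therefore does not solve \eqref{KE} with the weak limit of the data as initial condition, even for stable analytic profiles.
\end{remark}

\begin{remark}
If $\Fin$ does not depend on $x$, we recover the exponential damping of \cite{MV} for analytic data. If it does not depend on $\theta$, Corollary \ref{cor} is a version of the well-prepared case of \cite{G96}. Neither result is used below. Note also that (H4) restricts only the charge. For $d\ge2$ it holds with $\delta_0=0$ for a Maxwellian whose mean velocity is a Debye-scale shear flow $a\sin\theta_1\,e_2$. Some assumption beyond (H1) and (H2) is needed in Theorem \ref{thm1}, since a periodic BGK wave \cite{BGK} in the variable $\theta$ gives a stationary solution that is never neutral.
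\end{remark}

\begin{remark}
We treat neither magnetic fields nor macroscopic plasma waves of amplitude $1/\eps$, which (H2) excludes. Our profiles are analytic in $v$ and so contain arbitrarily fast particles, and resonances between fast particles and such waves are known to destroy uniform regularity \cite[Theorem 1.4]{BiG}.
\end{remark}

\subsubsection{Discussion of proofs}
We take the field as the only unknown. To compute the density at time $\tau$, we label each trajectory by its initial position and its \emph{mean} velocity on $[0,\tau]$. The density is then given by the formula of free transport, applied to a modified datum, however large the displacement caused by the macroscopic field. This change of variables goes back to Bardos and Degond \cite{BD}; related ones are used in \cite{HR,HNR}.

The main new ingredient is the weight \eqref{weight}. Its slowly decreasing radius and its Sobolev factor are taken from \cite{BMM,GNR}, and the linear decrease of the radius is that of the Cauchy--Kovalevskaya theorem. We divide by a power of the distance to the lattice of frequencies that contribute to the density at time $\tau$. This costs nothing on the lattice, still defines an algebra, and makes the influence of the field at time $s$ integrable in $\min(s,\tau-s)$. As a result, every velocity average is a bounded holomorphic function of the field on a fixed ball of a fixed Banach space (Proposition \ref{prop:mom}).

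Cauchy's inequalities then control all terms that are nonlinear in the field, and only linear problems remain. At the Debye scale we use the Penrose resolvent, estimated as in \cite{GNR}. At the macroscopic scale we use the oscillator equation of \cite{G96}, which is also central in \cite{GIRR}. Theorem \ref{thm2} follows from the uniform bounds by compactness and uniqueness.

\subsection{Plan of the paper}
Section \ref{sec2} introduces the norms and states their properties. Theorem \ref{thm1} is proved in Section \ref{sec3}, and Theorem \ref{thm2} and Corollary \ref{cor} in Section \ref{sec4}. The Appendix contains the proofs of Lemmas \ref{lem:alg} and \ref{lem:prod}.

\section{Technical inequalities}\label{sec2}

We fix $\sigma=3d+11$ and parameters
\[
0<\lambda\le\lambda_0/32,\qquad K\ge8,\qquad 0<T\le\lambda/K .
\]
Fast times satisfy $0\le s\le\tau\le T/\eps$. Unless otherwise stated, $C$ depends only on $d,\lambda_0,\lambda,M,c_0$, and \emph{not on $\eps$, $\tau$, $K$, $T$ or $\rion$}. For $j=(\xi,k)$ let
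\[
n_j=k+\eps\xi,\qquad\zeta_j(s)=(\xi,k,sn_j),\qquad r(s)=\lambda\big(2+\jb s^{-1/2}\big)-K\eps s\in[\lambda,3\lambda].
\]
Since $\eps s\le1$, we have
\begin{gather}
r(s)-r(\tau)\ge\frac\lambda2\,\frac{\tau-s}{\jb s^{1/2}\jb\tau}+K\eps(\tau-s),\label{gap}\\
|\zeta_j(s)|\ge\max\{|\xi|,\jb s|k|,\jb s|n_j|\},\qquad\sum_{j:\,k\ne0}\jb{\zeta_j(s)}^{1-\sigma}\le C\jb s^{-3}.\label{low}
\end{gather}
Our weight is
\begin{equation}\label{weight}
w_\tau(\zeta)=e^{r(\tau)|\zeta|}\frac{\jb\zeta^\sigma}{\jb{\nu_\tau(\zeta)}^5},\qquad\nu_\tau(\zeta)=\mathrm{dist}\big(\eta-\eps\tau\xi,\ \tau\Z^d\big).
\end{equation}
Consider functions $u(y,z,p)$ on $\T^d\times\T^d\times\R^d$ of the form $u=\int e_\zeta\,d\pi_u(\zeta)$, where $\pi_u$ is a complex (possibly vector or matrix valued) measure. With $B(\zeta_0)=\{\zeta_0+(0,0,\eta):|\eta|<1\}$, set
\[
|u|_\tau=\int e^{r(\tau)|\zeta|}d|\pi_u|,\qquad\|u\|_\tau=\sup_{\zeta_0}\int_{B(\zeta_0)}w_\tau\,d|\pi_u|,
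\]
and let $\cA_\tau$ be the Banach space defined by $\|\cdot\|_\tau$. Its elements extend holomorphically to $\Omega(\lambda)$, where they are bounded by $|u|_\tau$.

\begin{lemma}\label{lem:alg}
The following hold.
\begin{enumerate}
\item[\rm(a)] $|uu'|_\tau\le|u|_\tau|u'|_\tau$, $\ |u|_\tau\le C\|u\|_\tau$, and $\|uu'\|_\tau\le C\|u\|_\tau\|u'\|_\tau$.
\item[\rm(b)] $\|e^u\|_\tau\le C(1+\|u\|_\tau)^2e^{2|u|_\tau}$.
\item[\rm(c)] $\|\sum_je_{\zeta_j(s)}u_j\|_\tau\le C\sup_jw_\tau(\zeta_j(s))\|u_j\|_\tau$.
\item[\rm(d)] If $\Psi$ is holomorphic on $\Omega(\lambda_0/2)$ and $|\Psi|\le\jb p^{-d-1}$, then $w_\tau(\zeta)|\widehat{\Psi u}(\zeta)|\le C\|u\|_\tau$.
\item[\rm(e)] If $s\mapsto u(s)$ is pointwise continuous on $(0,\tau)$ and $\|u(s)\|_\tau\le h(s)$, with $h$ bounded and continuous, then $\|\int_0^\tau u\,ds\|_\tau\le\int_0^\tau h\,ds$. The same is true for $|\cdot|_\tau$.
\end{enumerate}
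\end{lemma}

We use (e) without further mention. Fields and densities $a(\tau,x,\theta)$ are measured by
\[
[a]_l=\sup_{\tau,j}\frac{A_j(\tau)}{\jb\xi^l}|\hat a_j(\tau)|\quad(l=0,1,2),\qquad A_j(\tau)=w_\tau(\zeta_j(\tau))=e^{r(\tau)|\zeta_j(\tau)|}\jb{\zeta_j(\tau)}^\sigma .
\]
Let $X$ be the space of complex functions with $[a]_0<\infty$ whose coefficients are continuous in $\tau$, and $X_{\rm f}=\{a\in X:\bar a=0\}$. Let $X_{\rm s}$ be the space of gradient fields $G(\tau,x)$ with continuous coefficients and $[G]_1<\infty$. By \eqref{low},
\begin{equation}\label{decay}
|a|+|\nabla_xa|\le C[a]_1,\qquad|a-\bar a|+|\nabla_\theta a|\le Ce^{-\lambda\tau}[a]_0 .
\end{equation}
The triangle inequality gives
\begin{equation}\label{ratio}
A_j(\tau)\le CA_{j'}(s)\exp\Big(4\lambda|\zeta_j(\tau)-\zeta_{j'}(s)|-\big(r(s)-r(\tau)\big)|\zeta_j(\tau)|\Big).
\end{equation}

\begin{lemma}\label{lem:prod}
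If $a,b$ do not depend on $\theta$, then $[ab]_l\le C[a]_l[b]_l$ for $l\le2$. If $a$ is arbitrary and $\bar b=0$, then $[\jb\tau^3\,\overline{ab}\,]_l\le C[a]_0[b]_l$ for $l\le1$.
\end{lemma}

We recall that a bounded map between open sets of complex Banach spaces is holomorphic as soon as its compositions with a separating family of continuous linear forms are holomorphic on complex lines (\cite[Theorem 3.1]{AN} and \cite[\S8]{Mu}). For us these forms are point values or Fourier coefficients, given by uniformly convergent series and integrals, so only the bounds have to be checked. The next lemma is an elementary case of \cite{EH}.

\begin{lemma}\label{lem:fix}
A holomorphic map from the open unit ball of a Banach space into its closed ball of radius $1/5$ has a unique fixed point, which is the limit of the iterates of $0$. If the map depends holomorphically on a parameter, so does the fixed point.
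\end{lemma}

\begin{proof}
By Cauchy's inequality the map is $\frac14$-Lipschitz on the ball of radius $1/5$. The iterates converge uniformly in the parameter.
\end{proof}

\section{Damped solutions on a time interval independent of $\eps$}\label{sec3}

We look for $f^\eps(t,x,v)=F(t/\eps,x,Nx,v)$ and $\eps E^\eps(t,x)=\bE(t/\eps,x,Nx)$, where
\begin{equation}\label{two}
\partial_\tau F+v\cdot DF+\bE\cdot\nabla_vF=0,\qquad F|_{\tau=0}=\Fin,\qquad D=\eps\nabla_x+\nabla_\theta .
\end{equation}
The symbol $in_j$ of $D$ can be small although $k\ne0$. Such modes are really macroscopic, and we treat them accordingly. Put $\chi_j=1$ if $k\ne0$ and $|n_j|>|k|/4$, and $\chi_j=0$ otherwise. For a charge $q\in X_{\rm f}$ define
\[
\cE q=-i\sum_{\chi_j=1}\frac{n_j}{|n_j|^2}\,\hat q_j\,e^{i(\xi\cdot x+k\cdot\theta)},\qquad
\mathcal Bq=-i\sum_{\chi_j=0,\ n_j\ne0}\frac{n_j}{\eps|n_j|^2}\,\hat q_j\,e^{i(\xi+Nk)\cdot x}.
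\]

\begin{lemma}\label{lem:EB}
We have $[\cE q]_0+[D\cE q]_0\le C[q]_0$ and $[\cE q-\nabla_\theta\Delta_\theta^{-1}q]_1+[\mathcal Bq]_0\le C\eps[q]_0$.
\end{lemma}

\begin{proof}
The first bound is clear. If $\chi_j=1$, then $\big|n_j/|n_j|^2-k/|k|^2\big|=\eps|\xi|/(|n_j||k|)\le4\eps|\xi|$. If $\chi_j=0$ and $k\ne0$, then $\eps|\xi|\ge\frac34|k|$, so $1/|k|\le2\eps|\xi|$. In this last case $\xi'=\xi+Nk$ satisfies $|\xi|\ge|\xi'|+N|k|/2$, whence $A_j\ge e^{\lambda N|k|/2}A_{(\xi',0)}$. As $\eps|n_j|\ge N^{-2}$ when $n_j\neq0$, we get $[\mathcal Bq]_0\le N^2\sum_{k\ne0}e^{-\lambda N|k|/2}[q]_0\le C\eps[q]_0$.
\end{proof}

In Sections \ref{s:char} and \ref{s:mom} we use only (H1), and the field is prescribed:
\[
\bE=\cE q+\eps G,\qquad(q,G)\in X_{\rm f}\times X_{\rm s},\qquad\vartheta:=[q]_0+K^{-1}[G]_1 .
\]
We take $\vartheta$ as the norm of $X_{\rm f}\times X_{\rm s}$.

\subsection{A priori estimates on the characteristics}\label{s:char}
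Fix $\tau>0$. We write the trajectory that starts at $(y,z)$ and has mean velocity $p$ on $[0,\tau]$ as
\begin{equation}\label{path}
s\mapsto\big(y+\eps(sp+Z(s)),\ z+sp+Z(s)\big),\qquad Z(0)=Z(\tau)=0 .
\end{equation}
Put $m(s)=\min(s,\tau-s)$ and $g(s)=\jb s(r(s)-r(\tau))$. Let $\mathcal P$ be the Banach space of functions $Z(s,y,z,p)\in\mathbb C^d$, continuous together with $\partial_pZ$, with norm
\[
\|Z\|_{\mathcal P}=\sup_{0<s<\tau}\max\Big\{\frac{4|Z(s)|_\tau}{g(s)},\ \frac{\|Z(s)\|_\tau}{m(s)},\ \frac{\|\partial_pZ(s)\|_\tau}s\Big\}.
\]
The value of a function $a(s,x,\theta)$ along \eqref{path} is
\[
a^Z(s)=\sum_j\hat a_j(s)\,e_{\zeta_j(s)}\,e^{in_j\cdot Z(s)} .
\]

\begin{lemma}\label{lem:along}
Let $\|Z\|_{\mathcal P}\le1$, and let $\psi(s)$ be pointwise continuous on $(0,\tau)$ with $\|\psi(s)\|_\tau\le1$. Then
\begin{gather}
|\bE^Z(s)|_\tau\le C\vartheta\big(\jb s^{-3}+K\eps\big),\label{I0}\\
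\Big\|\int_0^\tau\bE^Z\psi\,ds\Big\|_\tau+\Big\|\int_0^\tau m(s)(D\bE)^Z\psi\,ds\Big\|_\tau\le C\vartheta .\label{I1}
\end{gather}
\end{lemma}

\begin{proof}
Write $n=n_j$. By \eqref{low},
\begin{equation}\label{ng}
|n|g(s)\le\big(r(s)-r(\tau)\big)|\zeta_j(s)| .
\end{equation}
Hence $|e_{\zeta_j(s)}e^{in\cdot Z(s)}|_\tau\le e^{r(s)|\zeta_j(s)|}$. So the series defining $\bE^Z$ and $(D\bE)^Z$ converge uniformly, and \eqref{I0} follows from \eqref{low}. Moreover, by Lemma \ref{lem:alg}(b),
\begin{equation}\label{expZ}
\|e^{in\cdot Z(s)}\|_\tau\le C\jb{nm(s)}^2e^{|n|g(s)/2}.
\end{equation}

\emph{Estimate on the fast field.} Let $\nu=\nu_\tau(\zeta_j(s))=\mathrm{dist}((\tau-s)n,\tau\Z^d)$. We claim that
\begin{equation}\label{key}
e^{-|n|g(s)/2}\jb\nu^{-5}\le C\jb{nm(s)}^{-5}.
\end{equation}
If $\tau\le1$, then $g\ge\lambda m/4$ by \eqref{gap}, and \eqref{key} follows. Let $\tau>1$ and $b=|n|(\tau-s)/\tau$. If $b\le1/2$, then $\nu=|n|(\tau-s)\ge|n|m$. If $b>1/2$, then \eqref{gap} gives $|n|g\ge\frac\lambda4b\jb s^{1/2}$, so that
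\[
|n|m\le2bs\le4b^2\jb s\le(8|n|g/\lambda)^2 .
\]
This proves \eqref{key} in all cases. By \eqref{ng} we have $w_\tau(\zeta_j(s))\le A_j(s)e^{-|n|g(s)}\jb\nu^{-5}$. We combine this with \eqref{expZ}, \eqref{key} and Lemma \ref{lem:alg}(c). Since $|n|\ge1/4$ on the spectrum of $\cE q$, we obtain
\[
\|(\cE q)^Z(s)\|_\tau+\|(D\cE q)^Z(s)\|_\tau\le C[q]_0\jb{m(s)}^{-3}.
\]
As $\int_0^\tau\jb m^{-2}ds\le2$, the contribution of $\cE q$ to \eqref{I1} is at most $C[q]_0$.

\emph{Estimate on the slow field.} Now $j=(\xi,0)$ with $\xi\ne0$, and $n=\eps\xi$. We integrate in time before summing:
\[
\int_0^\tau\eps G^Z\psi\,ds=\sum_je_{\zeta_j(\tau)}u_j,\qquad u_j=\int_0^\tau\eps\hat G_j(s)\,e^{-i(\tau-s)n\cdot p}\,e^{in\cdot Z(s)}\psi(s)\,ds .
\]
Put $a=\eps(\tau-s)|\xi|$. Then $\|e^{-i(\tau-s)n\cdot p}\|_\tau\le Ce^{4\lambda a}$, $|n|m(s)\le a$, and $(r(s)-r(\tau))|\zeta_j(\tau)|\ge Ka$. By \eqref{ratio}, \eqref{ng} and \eqref{expZ},
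\[
A_j(\tau)\|u_j\|_\tau\le C[G]_1\int_0^\tau\eps|\xi|\jb a^2e^{8\lambda a-Ka/2}ds\le C[G]_1\int_0^\infty e^{-Ka/4}da\le\frac CK[G]_1 .
\]
Lemma \ref{lem:alg}(c) concludes. For $m(s)(DG)^Z$ the integrand has the additional factor $|n|m(s)\le a$, which does not affect the bound.
\end{proof}

Let $\Gamma(s,s')=\min(s,s')(\tau-\max(s,s'))/\tau$. Newton's equation for \eqref{path} is $Z=\mathcal Z(Z)$, where
\[
\mathcal Z(Z)(s)=-\int_0^\tau\Gamma(s,s')\,\bE^Z(s')\,ds' ,
\]
and the initial and final velocities are
\begin{equation}\label{WV}
W=p-\int_0^\tau\Big(1-\frac s\tau\Big)\bE^Z(s)\,ds,\qquad V=p+\int_0^\tau\frac s\tau\,\bE^Z(s)\,ds .
\end{equation}
For $\tau=0$ we set $W=V=p$.

\begin{proposition}\label{prop:char}
There is $\vartheta_0>0$, depending only on $d,\lambda_0,\lambda$, such that for $\vartheta<\vartheta_0$ the map $\mathcal Z$ has a unique fixed point in the open unit ball of $\mathcal P$. The functions $W-p$, $V-p$ and $\partial_pW-I$ depend holomorphically on $(q,G)$, with values in $\cA_\tau$, and
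\begin{equation}\label{WVest}
\|W-p\|_\tau+\|V-p\|_\tau+\|\partial_pW-I\|_\tau\le C\vartheta,\qquad|V-p|_\tau\le C\vartheta\big(\jb\tau^{-1}+K\eps\tau\big).
\end{equation}
\end{proposition}

\begin{proof}
The kernel satisfies
\[
\Gamma(s,s')\le s'(\tau-s)/\tau,\qquad\int_0^\tau\Gamma(s,s')\,ds'=\tfrac12s(\tau-s),\qquad\Gamma(s,s')\le m(s),\qquad s'\Gamma(s,s')\le s\,m(s').
\]
The first two relations, \eqref{I0} and \eqref{gap} give
\[
|\mathcal Z(s)|_\tau\le C\vartheta\Big(\frac{\tau-s}{\jb\tau}+K\eps s(\tau-s)\Big)\le C\vartheta g(s).
\]
The third and \eqref{I1} give $\|\mathcal Z(s)\|_\tau\le C\vartheta m(s)$. Finally,
\[
\partial_p\mathcal Z(s)=-\int_0^\tau s'\Gamma(s,s')\,(D\bE)^Z(s')\Big(I+\frac{\partial_pZ(s')}{s'}\Big)ds',
\]
so the fourth relation and \eqref{I1} give $\|\partial_p\mathcal Z(s)\|_\tau\le C\vartheta s$. Thus $\|\mathcal Z\|_{\mathcal P}\le C\vartheta$, and Lemma \ref{lem:fix} applies when $C\vartheta_0\le1/5$. The bounds \eqref{WVest} follow from \eqref{WV} in the same way, using $s(1-s/\tau)\le m(s)$ for $\partial_pW$.
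\end{proof}

\subsection{A priori estimates on the velocity averages}\label{s:mom}
We decrease $\vartheta_0$ so that $|W-p|_\tau\le\lambda_0/2$ and $|\partial_pW-I|_\tau\le1/2$. For $\varphi(v)=v^\alpha e^{i\omega\cdot v}$, with $|\alpha|\le3$ and $\omega\in\R^d$, define $\cM_\varphi=\cM_\varphi(q,G)$ by its Fourier coefficients:
\begin{equation}\label{mom}
(\widehat{\cM_\varphi})_j(\tau)=\int\varphi(V)\,H\,e_{-\zeta_j(\tau)}\,dy\,dz\,dp,\qquad H=\Fin(y,z,W)\det\partial_pW .
\end{equation}

\begin{proposition}\label{prop:mom}
If $\vartheta_0$ is small enough, then $\cM_\varphi$ is holomorphic from $\{\vartheta<\vartheta_0\}$ to $X$, and $[\cM_\varphi]_0\le Ce^{C|\omega|}$. For real $(q,G)$ one has $\cM_\varphi=\int\varphi F\,dv$, where $F$ solves \eqref{two}.
\end{proposition}

\begin{proof}
We expand
\[
\Fin(y,z,W)=\sum_\beta\frac{\partial_v^\beta\Fin(y,z,p)}{\beta!}(W-p)^\beta,\qquad\varphi(V)=\big(p+(V-p)\big)^\alpha e^{i\omega\cdot p}e^{i\omega\cdot(V-p)} .
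\]
Then $\varphi(V)H$ is a sum, over $\beta$ and $\alpha'\le\alpha$, of products $\Psi u$ with $\Psi=p^{\alpha'}\partial_v^\beta\Fin/\beta!$. By Cauchy's inequalities, $|\Psi|\le C^{|\beta|+1}\jb p^{-d-1}$ on $\Omega(\lambda_0/2)$. By \eqref{WVest} and Lemma \ref{lem:alg}(a),(b), $\|u\|_\tau\le Ce^{C|\omega|}(C\vartheta)^{|\beta|}$. Lemma \ref{lem:alg}(d) gives the bound after summation in $\beta$. Holomorphy in the norm $[\cdot]_0$ follows.

For real fields the iterates defining $Z$ are real, so \eqref{path} is the characteristic of \eqref{two} issued from $(y,z,W)$. It ends at $(y+\eps\tau p,z+\tau p,V)$. The map $p\mapsto W$ is a diffeomorphism of $\R^d$ with positive Jacobian, because $|\partial_pW-I|\le1/2$. Since $F(\tau)$ is the push-forward of $\Fin$ by the flow, this change of variables shows that \eqref{mom} is the $j$th coefficient of $\int\varphi F(\tau)\,dv$.

In particular, for real fields the coefficients are continuous in $\tau$. The class of $\cM_\varphi$ modulo the closed subspace $X$ is thus a holomorphic map that vanishes at all real points, hence everywhere.
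\end{proof}

We denote by $\rho,J,S,\Pi$ the averages corresponding to $\varphi=1$, $v$, $v\otimes v$ and $v\otimes v\otimes v$.

\subsection{A priori estimates on the Debye-scale charge}
The first equation to solve is $q=\rho-\bar\rho$. We compute the differential of its right-hand side with respect to $q$ at $(q,G)=0$. By \eqref{WV} and \eqref{mom}, the first variations of $W$ and $H$ are
\[
W_1=-\int_0^\tau\Big(1-\frac s\tau\Big)\sum_{j'}(\widehat{\cE q})_{j'}(s)\,e_{\zeta_{j'}(s)}\,ds\qquad\text{and}\qquad\nabla_p\cdot(\Fin W_1).
\]
After an integration by parts in $p$, the differential is $-\mathcal L$, where for $k\ne0$
\begin{equation}\label{calL}
(\widehat{\mathcal Lq})_j(\tau)=\sum_{j'}\int_0^\tau(\tau-s)\,\chi_{j'}\frac{n_j\cdot n_{j'}}{|n_{j'}|^2}\,\widehat{\Fin}\big(\zeta_j(\tau)-\zeta_{j'}(s)\big)\,\hat q_{j'}(s)\,ds .
\end{equation}
By (H1),
\begin{equation}\label{Fhat}
|\widehat{\Fin}(\zeta)|+|\nabla_\eta\widehat{\Fin}(\zeta)|\le Ce^{-\lambda_0|\zeta|}.
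\end{equation}

\begin{proposition}\label{prop:lin}
There are $\lambda$ and $K_0$, depending only on $d,\lambda_0,M,c_0$, such that for $K\ge K_0$ the operator $I+\mathcal L$ is invertible on $X_{\rm f}$, with $\|(I+\mathcal L)^{-1}\|\le C$.
\end{proposition}

\begin{proof}
Write $h=\tau-s$, $\ell=\xi-\xi'$ and $a=\eps h|\xi|$. We split $\mathcal L=L_1+L_2+L_3$, where
\[
(\widehat{L_1q})_{(\xi,k)}(\tau)=\sum_{\xi'}\int_0^\tau h\,\widehat{\Fin}(\ell,0,hk)\,\hat q_{(\xi',k)}(s)\,ds,
\]
$L_2$ consists of the terms of \eqref{calL} with $k'\ne k$, and $L_3$ is the remainder. When $k'=k$ we have $\zeta_j(\tau)-\zeta_{j'}(s)=(\ell,0,\eta)$ with $\eta=hk+\eps h\xi+\eps s\ell$. Hence, by \eqref{ratio},
\begin{equation}\label{diag}
|\eta-hk|\le a+T|\ell|,\qquad A_j(\tau)\le CA_{j'}(s)\,e^{8\lambda(|\ell|+h|k|)}e^{-3Ka/4}.
\end{equation}

\emph{Inversion of $I+L_1$.} For fixed $x$ and $k$, $L_1$ is the convolution in time with $h\tilde\mu(x,hk)$. The Laplace transform of this kernel is
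\[
\mathcal K(x,k,\gamma)=|k|^{-2}\int_0^\infty e^{-u\gamma/|k|}\,u\,\tilde\mu(x,uk/|k|)\,du .
\]
By (H1), $\tilde\mu$ and its first two $\eta$-derivatives are $O(e^{-\lambda_0|\eta|})$ for $|\mathrm{Im}\,x|<\lambda_0$. So, in the region $|\mathrm{Im}\,x|\le\lambda_0/2$, $\mathrm{Re}\,\gamma\ge-\lambda_0|k|/2$, the function $\mathcal K$ is holomorphic and uniformly Lipschitz in $(x,\gamma/|k|)$, and two integrations by parts give $|\mathcal K|\le C(|k|^2+|\gamma|^2)^{-1}$. By (H3) there is $\lambda_1\in(0,\lambda_0/2]$, depending only on $d,\lambda_0,M,c_0$, such that $|1+\mathcal K|\ge c_0/2$ for $|\mathrm{Im}\,x|\le\lambda_1$ and $\mathrm{Re}\,\gamma\ge-\lambda_1|k|$.

The operator $I-(I+L_1)^{-1}$ is the convolution with the inverse Laplace transform of $\mathcal K/(1+\mathcal K)$. Integrating on $\mathrm{Re}\,\gamma=-\lambda_1|k|$, we find that this kernel is holomorphic in $x$ and $O(e^{-\lambda_1h|k|})$ for $|\mathrm{Im}\,x|\le\lambda_1$. Its Fourier coefficients in $x$ are therefore $O(e^{-\lambda_1(|\ell|+h|k|)})$. \emph{We fix $\lambda=\lambda_1/16$.} Let $[\cdot]_{0,\tau}$ be the norm $[\cdot]_0$ restricted to times in $[0,\tau]$. By \eqref{diag}, $(I+L_1)^{-1}$ is bounded by $C$ in each of these norms.

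\emph{Estimate on $L_2$.} Let $\zeta=\zeta_j(\tau)-\zeta_{j'}(s)$ and $b=h\max(|n_j|,1)$. When $\chi_{j'}=1$ we have $|n_j|/|n_{j'}|\le4\jb\zeta$. By \eqref{gap}, \eqref{low}, \eqref{ratio} and \eqref{Fhat}, the kernel of $L_2$ multiplied by $A_j(\tau)/A_{j'}(s)$ is at most
\[
Cb\,e^{-3\lambda_0|\zeta|/4}\exp\big(-\tfrac\lambda2b\jb s^{-1/2}\big).
\]
Since $\zeta=\zeta_{j-j'}(s)+(0,0,hn_j)$ and $k\ne k'$, \eqref{low} gives $|\zeta|\ge\jb s-b$. If $b\le\jb s/2$, then $b\le\jb s/2\le|\zeta|$. If $b>\jb s/2$, then $b\jb s^{-1/2}\ge(b/2)^{1/2}$. In both cases the last display is at most $C\jb s^{-2}e^{-\lambda_0|j-j'|/2}$. Consequently
\[
[(I+L_1)^{-1}L_2q]_{0,\tau}\le C\int_0^\tau\jb s^{-2}[q]_{0,s}\,ds .
\]
The $l$th power of $(I+L_1)^{-1}L_2$ thus has norm at most $C^l/l!$, and $\|(I+L_1+L_2)^{-1}\|\le C$.

\emph{Estimate on $L_3$.} Here $k'=k$, and
\[
h\Big|\chi_{j'}\frac{n_j\cdot n_{j'}}{|n_{j'}|^2}-1\Big|\le4(a+T|\ell|).
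\]
Indeed, if $\chi_{j'}=1$ the left side is at most $4\eps h|\ell|$, and if $\chi_{j'}=0$ it equals $h\le2\eps h|\xi'|$. By \eqref{Fhat}, \eqref{diag} and the mean value theorem, the kernel of $L_3$ multiplied by $A_j(\tau)/A_{j'}(s)$ is at most
\[
C\jb h(a+T|\ell|)\,e^{-Ka/2}\,e^{-\lambda_0(|\ell|+h|k|)/4}.
\]
Hence $\|L_3\|\le C(K^{-1}+T)\le C/K$, which concludes the proof.
\end{proof}

From now on $\lambda$ is fixed and $K\ge K_0$. We set
\begin{equation}\label{qsharp}
q^\sharp=(I+\mathcal L)^{-1}(\rho-\bar\rho+\mathcal Lq),
\end{equation}
so that $q^\sharp=q$ if and only if $q=\rho-\bar\rho$.

\begin{lemma}\label{lem:q}
For $\vartheta\le\vartheta_0/2$ we have $[q^\sharp]_0\le C_1\big((\delta_0+K^{-1})^{1/2}+K^{-1}[G]_1+\vartheta^2\big)$, where $C_1$ depends only on $d,\lambda_0,M,c_0$.
\end{lemma}

\begin{proof}
At $(q,G)=0$ the coefficients of $\rho-\bar\rho$ are $\widehat{\Fin}(\zeta_j(\tau))$, $k\ne0$. By (H4), $|\widehat{\Fin}(\xi,k,\tau k)|\le\delta_0$. By \eqref{Fhat}, these coefficients are therefore bounded both by $\delta_0+CT|\xi|$ and by $Ce^{-\lambda_0|\zeta_j(\tau)|}$. Taking the geometric mean, we find that the value at the origin has norm at most $C(\delta_0+K^{-1})^{1/2}$. By Proposition \ref{prop:mom} and Cauchy's inequalities, the linear term in $G$ is $O(K^{-1}[G]_1)$ and the Taylor remainder is $O(\vartheta^2)$. The linear term in $q$ cancels in \eqref{qsharp}.
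\end{proof}

\subsection{A priori estimates on the macroscopic field}
We now take $G=G_0+\mathcal Bq$ with $G_0\in X_{\rm s}$. The second equation to solve is $\eps^2\nabla_x\cdot G_0=\bar\rho-\rion$. For real fields, the averages in $\theta$ of the moment equations of \eqref{two} are
\begin{equation}\label{moments}
\partial_\tau\bar\rho=-\eps\nabla_x\cdot\bar J,\qquad\partial_\tau\bar J=-\eps\nabla_x\cdot\bar S+\eps\bar\rho G+\overline{\rho\,\cE q},\qquad\partial_\tau\bar S=\Sigma,
\end{equation}
where $\Sigma:=-\eps\nabla_x\cdot\bar\Pi+\overline{J\otimes\bE+\bE\otimes J}$. The first two suggest the oscillator equation
\begin{equation}\label{osc}
\partial_\tau^2G_0+\rion G_0=\Q(\nabla_x\cdot\bar S-\mathcal N),\qquad G_0(0)=\partial_\tau G_0(0)=0,
\end{equation}
with
\[
\mathcal N:=\rion\mathcal Bq+\eps^2(\nabla_x\cdot G_0)\,G+\eps^{-1}\,\overline{q\,\cE q}.
\]
Let $c(\tau)=(1-\cos(\sqrt{\rion}\,\tau))/\rion$. For real or complex $(q,G_0)$ we define
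\begin{equation}\label{Gsharp}
G_0^\sharp(\tau)=c(\tau)\,\Q\nabla_x\cdot\bar S(0)+\int_0^\tau c(\tau-s)\,\Q\nabla_x\cdot\Sigma(s)\,ds-\int_0^\tau c'(\tau-s)\,\Q\mathcal N(s)\,ds .
\end{equation}
For real fields $\Sigma=\partial_\tau\bar S$, so \eqref{Gsharp} is Duhamel's formula after one integration by parts. In that case $G_0^\sharp=G_0$ implies \eqref{osc}.

\begin{lemma}\label{lem:G}
If $[q]_0\le1$ and $\vartheta<\vartheta_0$, then $[G_0^\sharp]_1\le C_2\big(1+K^{-1}(1+[G_0]_1)^2\big)$, where $C_2$ depends only on $d,\lambda_0,M,c_0$ and $\rion$.
\end{lemma}

\begin{proof}
Both $\nabla_x\cdot\Sigma$ and $\mathcal N$ have the form $\eps b+b'$ with
\[
[b]_2\le C(1+[G_0]_1)^2,\qquad[\jb\tau^3b']_1\le C .
\]
For $\nabla_x\cdot\Sigma$ we take $b'=\nabla_x\cdot\overline{J\otimes\cE q+\cE q\otimes J}$, and for $\mathcal N$ we take $b'=\eps^{-1}\overline{q\,\cE q}$. The bounds then follow from Proposition \ref{prop:mom} and Lemmas \ref{lem:prod} and \ref{lem:EB}, once we observe that, $\nabla_\theta\Delta_\theta^{-1}$ being antisymmetric,
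\[
\overline{q\,\cE q}=\overline{q\,(\cE q-\nabla_\theta\Delta_\theta^{-1}q)}.
\]
For $j=(\xi,0)$, \eqref{ratio} gives
\begin{equation}\label{slow}
A_j(\tau)\le CA_j(s)\,e^{-K\eps(\tau-s)|\xi|/2}.
\end{equation}
The functions $c$ and $c'$ are bounded in terms of $\rion$. Up to this factor, the terms $\eps b$ contribute $CK^{-1}[b]_2$ to $[G_0^\sharp]_1$, while the terms $b'$ and the first term of \eqref{Gsharp} contribute $C$.
\end{proof}

\subsection{Iterative scheme}
We choose the remaining constants in the following order.
\begin{enumerate}
\item Take $\delta\le\min(1,\vartheta_0/4)$ with $4C_1\delta\le1/10$, and then $\delta_0$ with $C_1(2\delta_0)^{1/2}\le\delta/20$. These do not depend on $\rion$.
\item Take $R=10C_2$, and let $\mathcal U=\{[q]_0<\delta,\ [G_0]_1<R\}$. On $\mathcal U$ we have $[G]_1\le R+C$.
\item Take $K\ge\max\{K_0,\delta_0^{-1},(1+R)^2\}$ so large that $K^{-1}[G]_1\le\min\{\delta,\delta/(20C_1)\}$ on $\mathcal U$, and that the factor $C/K$ in \eqref{Xi} below is less than $1$. Put $T=\lambda/K$.
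\end{enumerate}
Then $\vartheta\le2\delta$ on $\mathcal U$, and Lemmas \ref{lem:q} and \ref{lem:G} give $[q^\sharp]_0\le\delta/5$ and $[G_0^\sharp]_1\le R/5$. The map $(q,G_0)\mapsto(q^\sharp,G_0^\sharp)$ is built from the $\cM_\varphi$ by bounded multilinear operations, so it is holomorphic. By Lemma \ref{lem:fix}, its iterates starting from $0$ converge to a fixed point in $\mathcal U$. This fixed point is real, because the map preserves real pairs.

\subsection{Proof of Theorem \ref{thm1}}
Let $(q,G_0)$ be the fixed point and $F$ the solution of \eqref{two}. Then $q=\rho-\bar\rho$, and \eqref{osc} holds. Put $\Xi=\bar\rho-\rion-\eps^2\nabla_x\cdot G_0$. By \eqref{moments}, \eqref{osc} and (H2),
\[
\partial_\tau^2\Xi=-\eps^2\nabla_x\cdot(\Xi\,G),\qquad\Xi(0)=\partial_\tau\Xi(0)=0 .
\]
We integrate twice and use \eqref{slow}, Lemma \ref{lem:prod} and $[G]_1\le K$. This gives
\begin{equation}\label{Xi}
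[\Xi]_2\le CK^{-2}[G]_1[\Xi]_2\le\frac CK[\Xi]_2 .
\end{equation}
Since $[\Xi]_2$ is finite, $\Xi=0$. Hence $\rho-\rion=q+\eps^2\nabla_x\cdot G_0$.

Define $f^\eps$ and $E^\eps$ as at the beginning of this section. They solve the Vlasov equation with datum \eqref{data}. By the definitions of $\cE$ and $\mathcal B$, the field $E^\eps$ is a gradient and $\eps^2\nabla_x\cdot E^\eps$ differs from $\rho^\eps$ by a function of $t$ alone. This is the Poisson equation in \eqref{VP}. The bounds \eqref{main} follow from \eqref{decay}. They show that velocities change by a bounded amount along characteristics, so that
\begin{equation}\label{tail}
0\le F\le C\jb v^{-d-4}.
\end{equation}
For fixed $\eps$ the flow has bounded derivatives. The solution is therefore classical, and so it is unique.\qed

\section{Derivation of the kinetic Euler equation}\label{sec4}

The parameters are now fixed, and constants may depend on all of them, but not on $\eps$. We write $F^\eps,q^\eps,G^\eps,\bE^\eps$ for the objects just constructed, and
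\[
\Phi^\eps(\tau,x,\theta,\omega)=\int e^{i\omega\cdot v}F^\eps\,dv .
\]
All bounds and limits below are uniform in $(x,\theta)$ and locally uniform in $\omega$. By \eqref{two},
\[
\partial_\tau\Phi^\eps=-D\cdot\cM_{ve^{i\omega\cdot v}}+i\omega\cdot\bE^\eps\Phi^\eps .
\]
Hence, by Proposition \ref{prop:mom} and \eqref{decay},
\begin{equation}\label{equi}
|\nabla_{x,\theta,\omega}\Phi^\eps|\le C,\qquad|\Phi^\eps-\overline{\Phi^\eps}|\le Ce^{-\lambda\tau},\qquad|\partial_\tau\Phi^\eps|\le C(e^{-\lambda\tau}+\eps).
\end{equation}
By Ascoli's theorem, every sequence $\eps\to0$ has a subsequence along which
\[
\Phi^\eps(\tau)\to\Phi^{\rm c}(\tau)\ \text{ locally uniformly on }[0,\infty),\qquad\Phi^\eps(t/\eps)\to\Phi(t)\ \text{ locally uniformly on }(0,T],
\]
and $G^\eps(t/\eps,x)$ converges weakly-$*$ in $L^\infty$ to a gradient field $E$. By \eqref{equi}, $\Phi^{\rm c}(\tau)$ has a limit $\Phi_\infty$ as $\tau\to\infty$, and neither $\Phi$ nor $\Phi_\infty$ depends on $\theta$. Moreover $|\Phi(t)-\Phi^{\rm c}(\tau)|\le C(e^{-\lambda\tau}+t)$, so $\Phi$ extends to a Lipschitz function on $[0,T]$ with $\Phi(0)=\Phi_\infty$.

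By \eqref{tail}, $\Phi^{\rm c}$, $\Phi$ and $\Phi_\infty$ are the Fourier transforms in $v$ of functions $\Fc$, $f$ and $\mu_\infty$ that also satisfy \eqref{tail}. Trigonometric polynomials are dense in $L^1(\jb v^{-d-4}dv)$, so each convergence extends from $e^{i\omega\cdot v}$ to every $\varphi$ in this space.

\subsection{The initial layer}
\begin{proposition}\label{prop:layer}
The functions $\Fc$ and $\mu_\infty$ do not depend on the subsequence and satisfy part {\rm(i)} of Theorem \ref{thm2}. Moreover $\mu_\infty$ satisfies {\rm(H1)} with $(\lambda_0,M)$ replaced by $(\lambda,C)$.
\end{proposition}

\begin{proof}
The coefficients of $q^\eps=(\Phi^\eps-\overline{\Phi^\eps})|_{\omega=0}$ converge locally uniformly in $\tau$, and $[q^\eps]_0\le\delta$. By Lemma \ref{lem:EB}, $\bE^\eps$ converges locally uniformly to the field $\Ec$ associated with $\Fc$ in \eqref{cell}. This field is analytic in $\theta$ and $O(e^{-\lambda\tau})$. The term $\eps\nabla_x\cdot\cM_{ve^{i\omega\cdot v}}$ tends to zero uniformly, so for each $x$ the function $\Fc$ is a bounded weak solution of \eqref{cell}. Since the field is smooth in $\theta$, $\Fc$ is given by the characteristics and is the unique classical solution. Letting $\tau\to\infty$ in the conservation of mass, momentum and energy for \eqref{cell} gives the identities in (i).

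To prove analyticity, consider \eqref{mom} at $\tau=\eps^{-1/2}$, with $j=(\xi,0)$ and $\varphi=e^{i\omega\cdot v}$. By \eqref{equi}, its left-hand side tends to the $\xi$th coefficient of $\Phi_\infty$. On the right-hand side $\eps\tau\to0$, and $V-p\to0$ uniformly by \eqref{WVest}. The functions $H$ are holomorphic on $\Omega(\lambda)$ and bounded there by $C\jb p^{-d-4}$. By Montel's theorem a subsequence of $\int H\,dz$ converges to a function with the same properties. By dominated convergence this function has the same Fourier transform as $\mu_\infty$.
\end{proof}

\subsection{The limit system}
\begin{proposition}\label{prop:limit}
The pair $(f,E)$ solves \eqref{KE} with $f(0)=\mu_\infty$, and $f$ is analytic in $(x,v)$. On some interval $[0,T']$, it does not depend on the subsequence.
\end{proposition}

\begin{proof}
The average of \eqref{two}, written in the variable $t=\eps\tau$, is
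\[
\partial_t\overline{F^\eps}+v\cdot\nabla_x\overline{F^\eps}+G^\eps\cdot\nabla_v\overline{F^\eps}=-\eps^{-1}\nabla_v\cdot\overline{F^\eps\,\cE q^\eps}.
\]
For $t>0$ the right-hand side tends to zero in distributions, by \eqref{decay}. The velocity averages of $\overline{F^\eps}$ converge strongly and $G^\eps$ converges weakly, so we can pass to the limit on the left. With \eqref{main}, this shows that $(f,E)$ solves \eqref{KE}, and we have seen that $f$ is weakly continuous with $f(0)=\mu_\infty$. From $[G^\eps]_1\le C$ we get
\begin{equation}\label{Ebound}
|\hat E_\xi(t)|\le Ce^{-\lambda|\xi|}\jb\xi^{1-\sigma}.
\end{equation}
Thus $f$ is $\mu_\infty$ transported by an analytic flow, and is analytic. The first two moment equations of \eqref{KE} give
\begin{equation}\label{press}
\rion E=\Q\nabla_x\cdot\int v\otimes v\,f\,dv .
\end{equation}
In particular the coefficients of $E$ are continuous in $t$.

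For uniqueness, we apply Proposition \ref{prop:mom} to the datum $\mu_\infty$, with $\eps=1$, $q=0$, and new parameters $\lambda'=\lambda/32$, $K'$ and $T'=\min(T,\lambda'/K')$. We denote the corresponding objects by primes. The map
\[
G\mapsto\rion^{-1}\,\Q\nabla_x\cdot\cM'_{v\otimes v}(0,G)
\]
is holomorphic on the ball of radius $\vartheta_0'K'$ of $X'_{\rm s}$, and is bounded in $X'_{\rm s}$ independently of $K'$. By \eqref{Ebound}, $[E]_1'$ is also bounded independently of $K'$ and of the subsequence. For $K'$ large, Lemma \ref{lem:fix} shows that the map has only one fixed point in this ball, and by \eqref{press} it is $E$. Hence $E$ and $f$ are determined on $[0,T']$ by $\mu_\infty$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm2} and Corollary \ref{cor}}
\begin{proof}[Proof of Theorem \ref{thm2}]
We replace $T$ by $T'$. By Propositions \ref{prop:layer} and \ref{prop:limit}, part (i) holds and no extraction is needed. Consider
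\[
\Phi^\eps(t/\eps)-\Phi(t)-\Phi^{\rm c}(t/\eps)+\Phi_\infty .
\]
For fixed $\tau_1,t_1>0$, this tends to zero uniformly on $[0,\eps\tau_1]$ and on $[t_1,T]$. By \eqref{equi}, it varies by at most $C(e^{-\lambda\tau_1}+t_1)$ on $[\eps\tau_1,t_1]$. It therefore tends to zero uniformly on $[0,T]$. Taking $\theta=x/\eps$ gives \eqref{conv} for $\varphi=e^{i\omega\cdot v}$, and then for all $\varphi$ by density. Finally, $\bE^\eps-\Ec$ tends to zero locally uniformly in $\tau$ and is $O(e^{-\lambda\tau}+\eps)$, so it tends to zero uniformly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The pair $(f^\eps,E^\eps)$ solves $(\mathrm{VP}^\eps)$ if and only if $(\kappa^2f^\eps,E^\eps)$ solves $(\mathrm{VP}^{1/N})$. The corresponding profile $\kappa^2\Fin$ satisfies (H2) with density $\kappa^2\rion$. For this profile, the constant in (H1), the integral in (H3) and the left-hand side of (H4) are all $O(\kappa^2)$. For small $\kappa$ the assumptions thus hold with $M=1$, $c_0=1/2$ and the associated threshold $\delta_0$, which does not depend on the density.
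\end{proof}

\appendix
\section{Proofs of Lemma \ref{lem:alg} and Lemma \ref{lem:prod}}

\begin{proof}[Proof of Lemma \ref{lem:alg}]
Let $b(\zeta)=\jb\zeta^\sigma\jb{\nu_\tau(\zeta)}^{-5}$. The function $\nu_\tau$ is even and subadditive, and $\nu_\tau(\zeta)\le|\zeta|$. The last property and the choice of $\sigma$ give
\begin{equation}\label{A1}
\jb\zeta^5\le b(\zeta)\jb\zeta^{-3d-1},\qquad\text{hence}\qquad\int e^{r(\tau)|\zeta|}\jb\zeta^5d|\pi_u|\le C\|u\|_\tau .
\end{equation}
Let $\zeta=\zeta^1+\dots+\zeta^l$ with $l\ge2$, where $\zeta^1$ has the largest length. Then $\jb\zeta\le l\jb{\zeta^1}$ and $\jb{\nu_\tau(\zeta^1)}\le\jb{\nu_\tau(\zeta)}\jb{\zeta-\zeta^1}$. Therefore
\begin{equation}\label{A2}
b(\zeta)\le l^{\sigma+5}\,b(\zeta^1)\max_{i\ge2}\jb{\zeta^i}^5 .
\end{equation}
The measure associated with a product is the convolution of the measures of its factors. We integrate first in the largest frequency, which ranges over a translate of $B(\zeta_0)$, and use \eqref{A1} and \eqref{A2}. This yields
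\[
\|u_1\cdots u_l\|_\tau\le Cl^{\sigma+5}\sum_{i\ne i'}\|u_i\|_\tau\|u_{i'}\|_\tau\prod_{i''\ne i,i'}|u_{i''}|_\tau .
\]
The case $l=2$, together with \eqref{A1} and the triangle inequality, gives (a). We also get $\|u^l\|_\tau\le Cl^{\sigma+7}\|u\|_\tau^2|u|_\tau^{l-2}$, and summing the exponential series gives (b).

From \eqref{A1} and \eqref{A2} we deduce
\begin{equation}\label{A3}
w_\tau(\zeta+\zeta')\le Cw_\tau(\zeta)w_\tau(\zeta')\big(\jb\zeta^{-3d-1}+\jb{\zeta'}^{-3d-1}\big).
\end{equation}
So if $\zeta_0=(j_0,\eta_0)$, the weighted mass of $e_{\zeta_j(s)}u_j$ on $B(\zeta_0)$ is at most
\[
Cw_\tau(\zeta_j(s))\|u_j\|_\tau\big(\jb j^{-3d-1}+\jb{j_0-j}^{-3d-1}\big).
\]
Summation over $j\in\Z^{2d}$ gives (c).

For (d), a shift of contour gives $|\widehat\Psi(\zeta)|\le Ce^{-\lambda_0|\zeta|/2}$. Since $\widehat{\Psi u}(\zeta)=\int\widehat\Psi(\zeta-\zeta')\,d\pi_u(\zeta')$, \eqref{A3} implies
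\[
w_\tau(\zeta)|\widehat{\Psi u}(\zeta)|\le C\int e^{-\lambda_0|\zeta-\zeta'|/4}w_\tau(\zeta')\,d|\pi_u|(\zeta')\le C\|u\|_\tau .
\]

Finally, the measures of a sequence bounded in either norm are tight, and both norms are lower semicontinuous under weak convergence of measures. Closed balls are thus stable under pointwise limits. Applying this to Riemann sums gives (e).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prod}]
Let $\Lambda=\min(\jb{\zeta_j(\tau)},\jb{\zeta_{j'}(\tau)})$. Since $\zeta_{j+j'}=\zeta_j+\zeta_{j'}$, we have $A_{j+j'}\le CA_jA_{j'}\Lambda^{-\sigma}$. If $k=k'=0$, then $\jb{\zeta_j(\tau)}$ is comparable to $\jb\xi$, and the same inequality holds for the weights $A_j\jb\xi^{-l}$ with $\sigma-l$ in place of $\sigma$. Summation gives the first assertion.

In the second, only pairs with $k'=-k\ne0$ occur. As $\jb{\xi'}\le\jb{\xi+\xi'}\Lambda$, it suffices to sum $\Lambda^{1-\sigma}$ over the pairs with $j+j'$ fixed. By \eqref{low}, this sum is at most $C\jb\tau^{-3}$.
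\end{proof}

\end{document}
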